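\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb C\mathrm P}
\newcommand{\RP}{\mathbb R\mathrm P}
\newcommand{\bCP}{\overline{\mathbb C\mathrm P}}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\conj}{conj}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}\ }

\title[Exotic quotients of surfaces in $\CP^3$]
{On exotic and Spin quotients of surfaces in $\CP^3$ by complex conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14P25, 57K40, 57R55}
\keywords{Quotients by complex conjugation, imaginary curves, exotic smooth structures}

\begin{document}

\begin{abstract}
It is shown that the quotient of a nonsingular real surface in $\CP^3$ by complex conjugation can be an exotic $4$-manifold. We give an explicit octic whose quotient is diffeomorphic to $\overline{K3}\,\#\,16\CP^2$, and is therefore homeomorphic but not diffeomorphic to $35\CP^2\#\,3\bCP^2$. Changing one sign in its equation gives an octic whose quotient is Spin with signature $16$, and this leads to Spin quotients of unbounded signature in higher degrees. Thus the complete decomposability conjecture fails for surfaces in $\CP^3$, both smoothly and topologically.
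\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a nonsingular complex algebraic surface defined over $\R$, with complex conjugation $\conj$ and real part $X_\R$. The orbit space $Y=X/\conj$ is a closed oriented smooth $4$-manifold, doubly covered by $X$ with branching along $X_\R$. It is simply connected whenever $X$ is simply connected and $X_\R\ne\varnothing$. One has
\begin{equation}\label{chi}
\chi(Y)=\tfrac12\bigl(\chi(X)+\chi(X_\R)\bigr),\qquad b_2^+(Y)=p_g(X).
\end{equation}
Donaldson \cite{D1} raised the question of which smooth $4$-manifolds are obtained in this way.

A $4$-manifold is called \emph{completely decomposable} if it is a connected sum of copies of $\CP^2$, $\bCP^2$ and $S^2\times S^2$. For surfaces with real points, this property of $Y$ was established for quadrics and cubics by Letizia \cite{L}, for K3 surfaces by Donaldson \cite{D1}, and for many double planes by Akbulut \cite{Ak1} and Finashin \cite{F1}. Finashin also proved it for all rational surfaces \cite{F3}, and for complete intersections constructed by small perturbation \cite{F2}. The conjecture that it holds for all simply connected quotients is known as the CDQ conjecture; see \cite{F4} and \cite{Ak2}.

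Finashin and Shustin \cite{FS} disproved the general conjecture by constructing double coverings of a blown-up plane whose quotients are Spin with signature $16k$. Their examples are detected by the intersection form, so they do not decide whether a quotient can be exotic. Nor do they settle the classical case of surfaces in $\CP^3$. There the published results known to us are all positive: the conjecture holds in degrees at most $4$, and for some surface of each degree. Recent work concerns quotients that are not simply connected, such as the quotient of the Cartwright--Steger surface \cite{SS} and exotic quotients by free anti-symplectic involutions \cite{BSS}.

Here we show that exotic quotients occur among surfaces in $\CP^3$. A bar over a manifold denotes reversal of orientation.

\begin{theorem}\label{main}
There is a nonsingular real surface $X\subset\CP^3$ of degree $8$ such that
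\[
X/\conj\ \cong\ \overline{K3}\,\#\,16\,\CP^2 .
\]
In particular, $X/\conj$ is homeomorphic to $35\CP^2\#\,3\bCP^2$ but is not completely decomposable. The real part of $X$ is a connected orientable surface of genus $113$.
\end{theorem}

The conjecture also fails in $\CP^3$ at the level of homotopy types.

\begin{theorem}\label{spin}
For each $r\ge0$ there is a nonsingular real surface of degree $8\cdot2^r$ in $\CP^3$ whose quotient is simply connected and Spin, with signature $16\cdot 2^r$.
\end{theorem}

Through Theorem \ref{main}, gauge theory restricts the degenerations of a real surface. Recall that a rigid isotopy class is a connected component of the space of nonsingular real surfaces of a given degree.

\begin{corollary}\label{walls}
Let $X_0$ be an octic in the closure of the rigid isotopy class of the surface in Theorem \ref{main}. Then every node of $X_0$ is real. Near such a node, the real part of any member of the class close to $X_0$ is either a one-sheeted hyperboloid or empty.
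\end{corollary}

So every crossing of a wall of this class increases $\chi(X_\R)=-224$, although the Comessatti--Petrovskii inequality allows values down to $-230$.

The octics have explicit equations. In homogeneous coordinates $w_0,\dots,w_3$ put
\begin{equation}\label{sub}
\begin{aligned}
x&=w_2^2+w_3^2-w_0^2-w_1^2, & y&=w_1^2+w_3^2-w_0^2-w_2^2,\\
z&=w_1^2+w_2^2-w_0^2-w_3^2, & t&=(w_0^2+w_1^2+w_2^2+w_3^2)/(3-\delta),
\end{aligned}
\end{equation}
and let $X^\pm$ be the surface
\begin{equation}\label{octic}
(x^2+y^2+z^2-3t^2)^2=\e^2\,(x^2y^2+y^2z^2+z^2x^2\pm3xyzt-2\delta t^4).
\end{equation}
Here $\delta>0$ is small, and $\e>0$ is small depending on $\delta$. The surface $X^-$ proves Theorem \ref{main}, and $X^+$ is the case $r=0$ of Theorem \ref{spin}.

The surface $X^-$ is a smoothing of a $(\Z/2)^4$-covering of an ellipsoid, branched along four tangent plane sections and a pair of conjugate imaginary curves of bidegrees $(3,1)$ and $(1,3)$. The quotient of the ellipsoid is $\bCP^2$, and in it the branch locus is a limit of configurations isotopic to four lines and a conic. This accounts for the K3 summand. The covering has $16$ real cusp singularities, and we smooth each of them so that it contributes just one copy of $\CP^2$.

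Two ingredients are taken from earlier work. The use of an imaginary curve that meets its conjugate only at real points, together with Arnold's idea \cite{Ar} of factoring by commuting involutions in different orders, follows \cite{F1,FS}. The deformation of a double covering into a surface in $\CP^3$ is of Horikawa's type \cite{H}; its use in real algebraic geometry goes back to Kharlamov and was developed by Bihan \cite{B}.

We do not settle the conjecture for double planes or in degrees $5$, $6$, $7$, and we obtain an exotic quotient only in degree $8$.

The branch locus is studied in \S2 and the singularities in \S3. Theorem \ref{main} and Corollary \ref{walls} are proved in \S4, and Theorem \ref{spin} in \S5.

\section{An imaginary curve with ten real points on the ellipsoid}

In this section $t,x,y,z$ are independent homogeneous coordinates. Let $P$ be the ellipsoid defined by $q=x^2+y^2+z^2-3t^2$, and put
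\begin{gather*}
h_0=3t-x-y-z,\qquad h_1=3t-x+y+z,\\
h_2=3t+x-y+z,\qquad h_3=3t+x+y-z,\\
g=x^2y^2+y^2z^2+z^2x^2-3xyzt .
\end{gather*}
The planes $h_i=0$ touch the sphere $P_\R$ at the vertices $p_0,\dots,p_3$ of a regular tetrahedron. The quartic $g=0$ is Steiner's Roman surface. Even changes of the signs of $x,y,z$ preserve $q$ and $g$ and permute the $h_i$ transitively. From now on, $h_i=0$ and $g=0$ denote curves on $P$.

Let $\Pi\subset\CP^3$ be the plane $\xi_0+\xi_1+\xi_2+\xi_3=0$, and let $\ell_i\subset\Pi$ be the line $\xi_i=0$.

\begin{theorem}\label{curve}
{\rm(i)} The curve $g=0$ is the union of a nonsingular rational curve $B$ and its conjugate $\bar B$. They meet transversally at ten points, all of them real, which include $p_0,\dots,p_3$. The function $g/t^4$ is nonnegative on $P_\R$.

{\rm(ii)} All other singular points of the curve $gh_0h_1h_2h_3=0$ are imaginary. At each of them exactly two of the five curves $g=0$, $h_i=0$ meet, and they are nonsingular and transversal there.

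{\rm(iii)} There is a map $\pi\colon P\to\Pi$ which induces an orientation-reversing diffeomorphism $P/\conj\to\Pi$ and takes the curve $h_i=0$ to $\ell_i$. There is also a smooth family of embedded spheres $\beta_\tau\subset\Pi$, $0\le\tau\le1$, such that $\beta_0$ is the conic $\sum\xi_i^2=0$ and $\beta_1=\pi(B)$. Each $\beta_\tau$ meets each $\ell_i$ at exactly two points. These lie on no other $\ell_j$, and one of them is $\pi(p_i)$. All these intersections are transversal, except that $\beta_1$ is tangent to $\ell_i$ at $\pi(p_i)$.
\end{theorem}

\begin{proof}
\step1 Put $\omega=e^{2\pi i/3}$ and $(x_1,x_2,x_3)=(x,y,z)$. The formulas
\[
t=1+2uv,\qquad x_j=1-2uv+2(\omega^{-j}u+\omega^jv)
\]
identify $P$ with $\CP^1\times\CP^1$, with $\conj(u,v)=(\bar v,\bar u)$. In these coordinates
\[
h_0=12uv,\qquad h_j=4(u-\omega^j)(v-\omega^{-j}),\quad j=1,2,3.
\]
So $h_i=0$ is the union of the lines $L_i=\{u=u_i\}$ and $\bar L_i=\{v=\bar u_i\}$, where $u_0=0$ and $u_j=\omega^j$. Also $p_i=(u_i,\bar u_i)$.

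With $n=uv$ and $m=1-2n$, the elementary symmetric functions of $x,y,z$ are
\[
\sigma_1=3m,\qquad \sigma_2=3m^2-12n,\qquad \sigma_3=m^3-12mn+8(u^3+v^3).
\]
Since $g=\sigma_2^2-(2\sigma_1+3t)\sigma_3$, we get
\begin{equation}\label{g}
\begin{aligned}
g&=24\bigl(n+n^2(2n-3)^2+(2n-3)(u^3+v^3)\bigr)\\
&=24\,\bigl(v(2u^3+1)-3u^2\bigr)\bigl(u(2v^3+1)-3v^2\bigr).
\end{aligned}
\end{equation}
The two factors are conjugate, so $g\ge0$ on $P_\R$. Let $B$ be the graph of
\[
v=R(u)=\frac{3u^2}{2u^3+1}.
\]
(The map $u\mapsto\overline{R(u)}$ is the tetrahedral, or Apollonian, anti-rational map of complex dynamics \cite{LLMM,GH}.)

The curve $B$ has the real points $u=0$ and $u=\omega^j\alpha$, where $\alpha$ is one of the three real roots $1$, $(-1\pm\sqrt3)/2$ of $2\alpha^3-3\alpha+1$. These are ten distinct points of $B\cap\bar B$, and $B\circ\bar B=3^2+1^2=10$. This proves (i).

\step2 Since $R'(u)=6u(1-u^3)/(2u^3+1)^2$, the four critical points of $R$ are the $u_i$. Moreover,
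\begin{equation}\label{pre}
R^{-1}(\bar u_i)=\{u_i,u_i'\},\qquad u_0'=\infty,\quad u_j'=-\omega^j/2 .
\end{equation}
The eight points $u_i,u_i'$ are distinct. Hence $B$ meets $L_i$ only at $p_i$, and it meets $\bar L_i$ at $p_i$ and at $(u_i',\bar u_i)$. The last intersection is transversal and imaginary, and it lies neither on $\bar B$ nor on any other of the eight lines. The remaining singular points are the conjugates of these points and the points $L_i\cap\bar L_k$, $i\ne k$, which lie on neither $B$ nor $\bar B$. This proves (ii).

\step3 Send $(u,v)$ to the polynomial $f(T)=(T-u)(T-\bar v)$, taken up to a factor. This identifies $P/\conj$ with the symmetric square of $\CP^1$, and it reverses orientation because $v$ is conjugated. The coordinates
\[
\xi_0=-3f(0),\qquad \xi_j=f(\omega^j)
\]
identify the symmetric square with $\Pi$. This defines $\pi$, and $\pi^{-1}(\ell_i)=L_i\cup\bar L_i$.

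The restriction $\pi|_B$ is injective, since $B\cap\bar B$ is real. At a real point $p$ the kernel of $d\pi$ is $iT_pP_\R$. A complex line that meets this kernel nontrivially is $\conj$-invariant, and $T_pB$ is not, by (i). So $\pi|_B$ is an embedding.

Put $\zeta=\bar u$. The point $(u,R(u))$ goes to $f=(T-u)\bigl((2\zeta^3+1)T-3\zeta^2\bigr)$. Using $2\zeta^3-3\zeta^2+1=(1-\zeta)^2(1+2\zeta)$, we find
\begin{equation}\label{key}
4\xi_i=h_i(u,\bar u)\,\gamma_i,\qquad
\gamma_0=-3\zeta,\quad \gamma_j=\omega^{2j}+\zeta-2\omega^j\zeta^2 .
\end{equation}
We regard the $\gamma_i$ as binary quadratic forms in $\zeta$. They satisfy $\sum\gamma_i=\sum\gamma_i^2=0$, so they parametrize the conic $\beta_0$. The form $\gamma_i$ has two simple zeros, at $u=u_i$ and $u=u_i'$.

Identify the $u$-sphere with $P_\R$ and put $y_i=1-h_i/(3t)$. The map $y=(y_0,\dots,y_3)$ is a diffeomorphism from $P_\R$ onto the round sphere $\sum y_i=0$, $\sum y_i^2=4/3$. We have $y_i\le1$, with equality only at $p_i$. Define
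\[
\beta_\tau=[c_0\gamma_0:c_1\gamma_1:c_2\gamma_2:c_3\gamma_3],\qquad c_i=1-\tau y_i .
\]
By \eqref{key}, $\beta_1$ parametrizes $\pi(B)$. Both $\beta_0$ and $\beta_1$ take values in $\Pi$, hence so does every $\beta_\tau$.

For $\tau<1$ all the $c_i$ are positive. For $\tau=1$ the function $c_i$ vanishes only at $p_i$, and to second order. At $p_i$ the three numbers $c_j$, $j\ne i$, are equal. This gives all the assertions about intersections with the lines.

\step4 It remains to show that $\beta_\tau$ is an embedding for $0<\tau<1$. Let $\Pi^\circ\subset\Pi$ be the set of points $\xi$ whose coordinates span $\C$ over $\R$. It is the complement of a standard $\RP^2$, so it is simply connected. For $\xi\in\Pi^\circ$, the real relations $\sum r_i\xi_i=0$ form a plane in $\R^4$ containing $\mathbf 1=(1,1,1,1)$. This defines a smooth map
\[
\rho\colon\Pi^\circ\to\mathrm P(\R^4/\R\mathbf 1)=\RP^2,
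\]
which lifts to a map $\wt\rho\colon\Pi^\circ\to S^2$.

Since $\sum\gamma_i^2=0$ and $c_i>0$, the map $\beta_\tau$ takes values in $\Pi^\circ$. Since $\sum\gamma_i=0$, the point $\rho\circ\beta_\tau$ is the class of the vector $(1/c_i)$. Let $\dot c=(\dot c_i)$ be a tangent vector to the sphere traced out by $c=(c_i)$. Then $\sum\dot c_i=\sum c_i\dot c_i=0$. If $\dot c$ is in the kernel of $d(\rho\circ\beta_\tau)$, then $\dot c_i/c_i^2=a/c_i+b$ for some real $a,b$, and so
\[
\sum\dot c_i^2/c_i=\sum\dot c_i(a+bc_i)=0 .
\]
Hence $\dot c=0$. Thus $\wt\rho\circ\beta_\tau\colon S^2\to S^2$ is a local diffeomorphism, and therefore a diffeomorphism. It follows that $\beta_\tau$ is an embedding.
\end{proof}

\section{Quotients of two real singularities and of their smoothings}

Let $f,f_1,f_2$ be holomorphic germs at $0\in\C^2$ which are real with respect to $(u,v)\mapsto(\bar v,\bar u)$. Extend this involution by the usual conjugation of $w$ and $s$. We consider two types of real surface singularities, each with a fixed smoothing, where $\delta>0$ is small.

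\smallskip
\emph{Type A}: $s^2=f$, where $f(0)=0$ is a nondegenerate minimum of $f$ on the real plane. The smoothing is $s^2=f-\delta$.

\emph{Type B}: $w^2=f_1$, $s^2=f_2$, where
\begin{equation}\label{B}
f_1=\lambda uv+O(3),\qquad f_2-f_1=\kappa(u^3+v^3)+O(4),\qquad \lambda>0,\ \kappa\in\R\setminus\{0\} .
\end{equation}
The smoothing is $w^2=f_1-\delta$, $s^2=f_2-\delta$.

\smallskip
By a \emph{Milnor neighborhood} of a real singular point we mean a small sublevel set of a nonnegative $\conj$-invariant real analytic function which vanishes only at that point. Any two such neighborhoods are isotopic \cite{Du}, and averaging the vector field makes the isotopy equivariant. By Cerf's theorem \cite{C}, a boundary component $S^3$ of a $4$-manifold can be capped with a ball in only one way, up to diffeomorphism.

\begin{theorem}\label{local}
Let $X_0$ be an irreducible real projective surface all of whose singular points are real and of type A or B, with $k$ of type B. Let $\wt X_0$ be its resolution described in Step 1 below. Let $X_\delta$ be a real deformation of $X_0$ which induces the above smoothing at each singular point. Then

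{\rm(i)} $\wt X_0/\conj$ is obtained from $X_0/\conj$ by replacing the quotients of Milnor neighborhoods of the singular points with $4$-balls;

{\rm(ii)} $X_\delta/\conj\cong(\wt X_0/\conj)\,\#\,k\,\CP^2$.
\end{theorem}

\begin{proof}
\step1 Blow up the origin of the $(u,v)$-plane and normalize the covering. For type A this gives a nonsingular surface, and the exceptional curve is a real conic with real points. Its quotient is a disc. The quotient of its tubular neighborhood is a regular neighborhood of this disc, hence a ball.

For type B, use the chart $u=e$, $v=e\eta$. There $f_i=e^2\wt f_i$, with
\[
\wt f_1=\lambda\eta+O(e),\qquad \wt f_2-\wt f_1=\kappa e(1+\eta^3)+O(e^2).
\]
So $\wt f_1,\wt f_2$ are local coordinates at $e=\eta=0$, and the surface $\wt w^2=\wt f_1$, $\wt s^2=\wt f_2$ is nonsingular. The other chart is conjugate to this one. The exceptional divisor consists of two real conics $\wt s=\pm\wt w$. Both have real points, and they meet transversally at a pair of conjugate imaginary points. The quotient of the divisor is a pair of discs meeting transversally at one interior point. The quotient of its neighborhood is a plumbing of two disc bundles over discs, which is again a ball. This proves (i), and shows that the link of each singular point has quotient $S^3$.

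\step2 For type A, the smoothing is $a^2+b^2-s^2=\delta$ in real Morse coordinates. Its Milnor fiber is an invariant tubular neighborhood of the sphere $a,b\in\R$, $s\in i\R$, on which $\conj$ acts as a reflection. So its quotient is a ball. (This case is well known; cf.\ \cite{L,F1}.)

\step3 We show that the Milnor fiber of type B, with its involution, does not depend on $f_1,f_2$. Changing the signs of $u,v$, we may assume $\kappa>0$. The pairs satisfying \eqref{B} with $\kappa>0$ form a convex set, so it suffices to consider a segment of such pairs.

Each curve $f_i=0$ has two nonsingular branches, tangent to the coordinate axes. The two branches tangent to the same axis have intersection multiplicity exactly $2$. Hence there is a small ball $U$, the same for the whole segment, in which the four branches meet only at $0$ and are transversal to the concentric spheres, and in which the $f_i$ have no critical points other than $0$. The intersection number of $f_1=0$ and $f_2=0$ in $U$ is $6$.

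For small $\delta$, the curves $f_1=\delta$ and $f_2=\delta$ are nonsingular in $U$, transversal to $\partial U$, and disjoint on $\partial U$. By \eqref{B}, the function $f_2-f_1$ changes sign six times along the oval $f_1=\delta$. So the two curves meet at six distinct real points. These account for the whole intersection number, so they are transversal intersections and there are no others.

The surfaces $w^2=f_1-\delta$, $s^2=f_2-\delta$ over $U$ thus form a smooth proper family of manifolds with boundary and involution, and the claim follows. Let $N$ be the quotient of this Milnor fiber, capped with a ball. Outside Milnor neighborhoods, $X_\delta$ and $X_0$ are equivariantly diffeomorphic. Therefore
\begin{equation}\label{sum}
X_\delta/\conj\cong(\wt X_0/\conj)\,\#\,kN .
\end{equation}

\step4 To identify $N$, we apply \eqref{sum} to the surfaces $K_\delta\subset\mathrm P(1,1,1,1,2)$ given by
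\[
w^2=uv-\delta t^2,\qquad s^2=(ut+v^2)(vt+u^2)-\delta t^4 .
\]
They are $(\Z/2)^2$-coverings of the plane $(u:v:t)$, in which $\conj(u:v:t)=(\bar v:\bar u:\bar t)$.

The conics $ut+v^2=0$ and $vt+u^2=0$ meet transversally at four real points: the origin and the three points with $t=1$, $v^3=-1$, $u=\bar v$. Away from the origin, the lines $uv=0$ meet these conics only at $(1:0:0)$ and $(0:1:0)$, transversally. So $K_0$ has one singular point of type B, six of type A, and no others.

The surface $K_0$ is rational. Indeed, its function field is obtained from $\C(u,v)$ by adjoining square roots of $u/v$ and $(u+v^2)/(v+u^2)$, and these two functions generate $\C(u,v)$. By Finashin's theorem \cite[Theorem 1.1.1]{F3}, the quotient of a nonsingular real rational surface with real points is diffeomorphic to $\#\,m\bCP^2$ for some $m\ge0$. This applies to $\wt K_0$.

For small $\delta>0$, the surface $K_\delta$ is a double covering of a nonsingular quadric branched along a nonsingular curve of bidegree $(4,4)$. So it is a K3 surface. Its real part lies over the complement in $\RP^2$ of four discs. One of these discs is the union of two discs and has six corners. The projection has $4$ preimages over an interior point, $2$ over a point of an edge, and $1$ over a corner. So the Euler characteristic of the real part is
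\[
4\cdot(-3)-2\cdot6+6=-18 .
\]
By \eqref{chi}, $\chi(K_\delta/\conj)=3$. By Donaldson's hyperk\"ahler rotation argument \cite{D1}, the quotient of a real K3 surface with real points is orientation-preservingly diffeomorphic to a rational surface. Thus $K_\delta/\conj\cong\CP^2$.

Now \eqref{sum} reads $\CP^2\cong m\bCP^2\#\,N$. Hence $m=0$ and $N\cong\CP^2$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\step1 The substitution \eqref{sub} is equivalent to $4w_i^2=h_i-\delta t$, $i=0,\dots,3$. Using it, regard $q$ and $g$ as forms in $w$ of degrees $4$ and $8$. Let $X_{\delta,\e}\subset\mathrm P(1,1,1,1,4)$ be the surface
\[
q=\e s,\qquad s^2=g-2\delta t^4 .
\]
It avoids the singular point $w=0$ of the ambient space. For $\e\neq0$, eliminating $s$ identifies it with the octic $X^-$.

For $\e=0$ we get a real Galois covering $X_\delta\to P$, branched along the five curves $h_i=\delta t$ and $g=2\delta t^4$. Its group $G\cong(\Z/2)^4$ is generated by the sign changes $e_0,\dots,e_3,e_4$ of $w_0,\dots,w_3,s$, with the single further relation $e_0e_1e_2e_3=1$. It commutes with $\conj$.

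We shall see that $X_\delta$ is nonsingular for small $\delta>0$. Then, for small $\e$, the octic $X^-$ is nonsingular and equivariantly diffeomorphic to $X_\delta$.

\step2 Consider $X_0$. By Theorem \ref{curve}(ii), it is nonsingular except over the ten real points of $B$. At the six of these points other than the $p_i$, all $h_i/t$ are positive and $g/t^4$ has a nondegenerate minimum. So over each of them there are $8$ real singular points of type A.

At $p_0$ the functions $h_j/t$, $j=1,2,3$, are positive. So over a neighborhood of $p_0$ the surface $X_\delta$ splits into four $\conj$-invariant pieces. After rescaling $w_0$ and $s$ by real units, each piece has the form $w^2=f_1-\delta$, $s^2=f_2-\delta$, where by \eqref{g}
\[
f_1=\frac{h_0}{t}=12uv+O(4),\qquad f_2=\frac{g}{2t^4}=12uv-36(u^3+v^3)+O(4).
\]
This is type B. By symmetry, the same holds at the other $p_i$. Hence $X_\delta$ is nonsingular, and Theorem \ref{local} gives
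\begin{equation}\label{dec}
X^-/\conj\cong(\wt X_0/\conj)\,\#\,16\,\CP^2 .
\end{equation}

\step3 We prove that $\wt X_0/\conj\cong\overline{K3}$. Put $\Lambda=\ell_0\cup\dots\cup\ell_3$. The group $G$ acts on $X_0/\conj$ with quotient $P/\conj=\Pi$. Since $h_i/t$ and $g/t^4$ are nonnegative on $P_\R$, every point of $X_0$ over $P_\R$ is real. So the map $X_0/\conj\to\Pi$ is an unbranched $G$-covering outside $\Lambda\cup\beta_1$. The meridians of $\ell_i$ and $\beta_1$ have monodromy $e_i$ and $e_4$. They generate $H_1$ of the complement, so they determine the covering.

For $\tau<1$, let $Z_\tau\to\Pi$ be the $G$-covering branched along $\Lambda\cup\beta_\tau$ with the same monodromy. For $\tau=0$ it is the surface
\[
\sum w_i^2=0,\qquad s^2=\sum w_i^4 .
\]
This is a double covering of a quadric branched along a nonsingular curve of bidegree $(4,4)$, that is, a K3 surface. By Theorem \ref{curve}(iii), the configurations $\Lambda\cup\beta_\tau$, $0\le\tau<1$, form a smooth family with normal crossings, so they are ambient isotopic. Hence $Z_\tau\cong K3$ for all $\tau<1$.

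Choose small round balls in affine charts of $\Pi$, centered at the images of the ten real points of $B$. Their preimages in $X_0$ are Milnor neighborhoods of the singular points. Outside these balls, the configurations $\Lambda\cup\beta_\tau$ have normal crossings and are transversal to the boundary spheres for all $\tau$ close to $1$, including $\tau=1$. So the parts of $X_0/\conj$ and $\overline{Z_\tau}$ lying over the complement of the balls are diffeomorphic as oriented manifolds. By Theorem \ref{local}(i), it remains to check that, for $\tau<1$ close to $1$, the part of $Z_\tau$ over each ball is a disjoint union of $4$-balls.

In six of the balls the branch locus is a single disc, $C^1$-close to a flat one, and the claim is clear. In the ball $D$ centered at $\pi(p_i)$, take unitary linear coordinates $(a,b)$ with $\ell_i=\{b=0\}$. Since $\beta_1$ is tangent to $\ell_i$, the disc $\beta_\tau\cap D$ lies in the graph of a $C^1$-small function $b=\psi(a)$ defined on a round disc. The only zero of $\psi$ is $a=0$, and it is nondegenerate. As $\mu$ decreases from $1$ to $0$, the graphs of $\psi(\mu a)/\mu$ move this disc to a real linear plane. They stay transversal to $\partial D$ and meet $\ell_i$ only at the center, transversally. So the branch locus in $D$ is a standard pair of transversal discs. Each component of the covering over $D$ is then the standard $(\Z/2)^2$-covering $(a,b)\mapsto(a^2,b^2)$, and is a ball.

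Thus $\wt X_0/\conj\cong\overline{K3}$, and by \eqref{dec} we get $X^-/\conj\cong\overline{K3}\,\#\,16\CP^2$.

\step4 This manifold is simply connected, and its intersection form is odd with $b_2^+=35$ and $b_2^-=3$. By Freedman's theorem \cite{Fr}, it is homeomorphic to $35\CP^2\#\,3\bCP^2$. With the orientation reversed, it is a blown-up K3 surface, with $b_2^+=3$. By Donaldson's theorem \cite{D2}, a simply connected projective surface is not a connected sum of two smooth manifolds both having $b_2^+>0$. Hence the quotient is not completely decomposable.

The real part of $X_\delta$ is the preimage of a sphere with ten holes, and each of the five branch curves contributes an arc to the boundary of this region. So $G$ acts transitively on the components of the real part, and every $e_i$ preserves each component. Hence the real part is connected. It is orientable because the degree is even. An octic has $\chi=304$, so \eqref{chi} gives $\chi(X^-_\R)=80-304=-224$, and the genus is $113$. (As a check, the region has $24$ corners, and a direct count gives $16(-8-24/4)=-224$.) \qed

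\begin{proof}[Proof of Corollary \ref{walls}]
The quotient $Y=X^-/\conj$ contains no smoothly embedded sphere of negative self-intersection. Otherwise a blow-up of $\overline Y$ would contain a sphere of square $+1$ and would split off $\CP^2$, contrary to Donaldson's theorem quoted above.

Let $X$ be a member of the rigid isotopy class close to $X_0$, so that $X/\conj\cong Y$. An imaginary node of $X_0$ gives a vanishing sphere in $X$ disjoint from its conjugate, and so a sphere of square $-2$ in $Y$. Hence all nodes are real.

Near a real node, $X$ is given in real Morse coordinates by $\pm z_1^2\pm z_2^2\pm z_3^2=c$ with $c>0$. If all three signs are positive, the vanishing sphere is real and has square $-4$ in $Y$. If exactly one sign is positive, $\conj$ acts on the vanishing sphere as a rotation, and its quotient is a smooth sphere of square $-1$. Both cases are excluded. The two remaining cases are those in the statement.
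\end{proof}

\section{Proof of Theorem \ref{spin}}

We use the standard formulas for a double covering $p\colon Z\to Q$ of a simply connected closed oriented $4$-manifold, branched along an oriented surface of class $2\theta$:
\begin{equation}\label{cov}
\sigma(Z)=2\sigma(Q)-2\theta^2,\qquad w_2(Z)=p^*\bigl(w_2(Q)+\theta \bmod 2\bigr).
\end{equation}
All the surfaces constructed below lie in $\CP^3$ and have real points, so their quotients are simply connected. We prove the theorem by induction on $r$, with the additional assertion that some real line meets the surface transversally and only at real points.

\step1 Let $r=0$. Changing the signs of $x,y,z$, we can describe $X^+$ as in \S4, with the same $g$ and with $h_i$ replaced by $h_i'=6t-h_i$. In the coordinates of \S2,
\[
h_0'=6,\qquad h_j'=8(u+\omega^j/2)(v+\omega^{-j}/2).
\]
So the curve $h_i'=0$ consists of the lines $u=u_i'$ and $v=\bar u_i'$.

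By \eqref{pre}, $R(u_i')=\bar u_i$ differs from every $\bar u_k'$, and no $\bar u_k'$ is a critical value of $R$. Hence $B$ meets these eight lines transversally, at imaginary points, and away from their mutual intersections. The covering $X_0$ therefore has only singular points of type A. They lie over the ten real points of $B$ and the four points $(u_i',\bar u_i')$.

By Theorem \ref{local} and the argument of Step 3 in \S4, we have $X^+/\conj\cong\overline Z$. Here $Z$ is the $G$-covering of $\Pi$ branched along four lines in general position and the sphere $\beta_1$, which is transversal to them.

The intermediate covering $V=Z/\langle e_4\rangle$ is a nonsingular quadric. A line in $\Pi$ pulls back to twice the hyperplane class $H$ of $V$. Since $\beta_1$ is isotopic to a conic, its preimage in $V$ is an oriented surface of class $4H$. As $w_2(V)=0$, $\sigma(V)=0$ and $H^2=2$, formulas \eqref{cov} give $w_2(Z)=0$ and $\sigma(Z)=-16$. So $X^+/\conj$ is Spin with signature $16$.

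For $\delta=0$, the restriction of $q$ to the line $w=(a,a,b,b)$ is $\frac83(a^4-4a^2b^2+b^4)$, which has four distinct real roots. Move the line slightly so that the right-hand side of \eqref{octic}, with $\delta=0$, is positive at the four intersection points. For small $\delta$ and $\e$, each of these points splits into two real points of $X^+$. This gives the required line.

\step2 Let $S=\{F=0\}$ be a nonsingular real surface of degree $d$ which meets a real line $l$ at $d$ distinct real points. Choose two real planes through $l$. Let $a$ and $b$ be products of $d$ generic real linear forms close to the equations of the first and the second plane respectively. Then $a=b=0$ meets $S$ transversally at $d^3$ points, all of them real. By Bertini's theorem, after a real change of basis in the pencil spanned by $a$ and $b$, the curve $C=\{a+ib=0\}\subset S$ is nonsingular.

The curves $C$ and $\bar C$ meet transversally and only at real points. So, as in Step 3 of \S2, $C$ embeds in $Q=S/\conj$. Its class in $S$ is a multiple of the hyperplane class, which $\conj$ negates. Since $H_2(Q)$ is torsion-free, $C$ is null-homologous in $Q$.

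The surface $F=0$, $s^2=a^2+b^2$ has only singular points of type A, and all its points over $S_\R$ are real. Put $\Phi=a^2+b^2-\delta(\sum w_i^2)^d$. By Theorem \ref{local} and the argument of Step 3 in \S4, the smoothing $F=0$, $s^2=\Phi$ has as its quotient the double covering of $Q$ branched along $C$. Deforming the first equation to $F=\e s$, we obtain a nonsingular surface $F^2=\e^2\Phi$ of degree $2d$ in $\CP^3$ with the same quotient.

By \eqref{cov} with $\theta=0$, this quotient has signature $2\sigma(Q)$, and it is Spin if $Q$ is. Finally, a generic real line close to $l$ meets $S$ at $d$ real points where $a^2+b^2>0$. For small $\delta$ and $\e$, it meets the new surface at $2d$ distinct real points. This completes the induction. \qed

\end{document}
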